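# Error Correction With Side Information: Geometry and the Decoding Radius of Gaussian Codes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many adversarial errors a real Gaussian code of constant rate can correct efficiently. Linear programming is known to stop at a fraction $0.239$ of errors, whereas exhaustive search reaches $1/2$. We give a deterministic polynomial-time decoder that corrects every fraction below an explicit constant $\eta_2\approx 0.3121$. It builds side information about the errors from the received word and then decodes exactly by $\ell_1$-$\ell_1$ minimization. Above $\eta_2$, we prove a matching lower bound for low-degree polynomials. For sparse messages and compressive measurements, the same barrier appears already at $0.239$. Both constants are explained by the geometry of a plane curve.

## I. Introduction

A message $x^\star\in\mathbb R^n$ is encoded as $Ax^\star$, where $A\in\mathbb R^{m\times n}$ has i.i.d. standard Gaussian entries. An adversary who knows $A$ and $x^\star$ overwrites some of the symbols, so that we receive
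$$y=Ax^\star+e,\qquad \|e\|_0\le \eta m. \tag{1}$$
Candès and Tao [1] proposed to decode by solving
$$\underset{x}{\text{minimize}}\quad \|y-Ax\|_1. \tag{2}$$
Dwork, McSherry and Talwar [2] found the exact reach of (2) at constant rate, that is, for $m=O(n)$. It corrects any fraction of errors below
$$\eta_1:=\Pr\big(|Z|>\sqrt{2\log 2}\big)\approx0.239,\qquad Z\sim N(0,1),$$
and no fraction above it. Yet $y$ determines $x^\star$ for every $\eta<1/2$. This leaves two questions: *Can an efficient decoder go beyond $\eta_1$ at constant rate? If so, where does efficient decoding stop?*

**Decoding with side information.** The sparse vector $e$ is known modulo the range of $A$, so finding it is a compressed sensing problem. Mota, Deligiannis and Rodrigues [3] showed that such problems become much easier given a vector $w$ resembling the target. After adding a second $\ell_1$ penalty centered at $w$, the components where $w$ overshoots the target cost very little. The corresponding decoder is
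$$\underset{x}{\text{minimize}}\quad \|y-Ax\|_1+\|y-Ax-w\|_1. \tag{3}$$

**Our strategy.** In (1) no side information is supplied, so we compute it from $y$. We solve (2), shrink its error by a large constant factor with a spectral method, and let $w$ be twice the largest residuals. Program (3) then returns $x^\star$ exactly, whatever the magnitudes of the errors. This works for every $\eta<\eta_2\approx0.3121$. For $\eta>\eta_2$, we construct errors that hide $x^\star$ from all polynomials of degree $o(n)$.

**Related work.** Karmalkar and Price [4] showed that $\ell_1$ regression also has threshold $\eta_1$ for $s$-sparse messages and $O(s\log(n/s))$ measurements. Decoding with $\ell_p$, $p<1$, tolerates more errors [4], [5], but no efficient way of solving that program is known. Iterative trimming [6] has guarantees below $\eta_1$. List-decodable regression [7], [8] handles every $\eta<1/2$, with $m$ a large power of $n$. To our knowledge, neither an efficient constant-rate decoder beyond $\eta_1$ nor a barrier below $1/2$ was known for (1).

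Several of our tools are borrowed. Feeding one $\ell_1$ solution into a second program is analyzed in [9]. Response-weighted spectral methods are standard in phase retrieval [10], and guessing a step inside a spectral subspace appears in [11], [12]. Selection by the median residual is due to Rousseeuw [13]. Hardness by moment matching comes from [14] and was applied to list-decodable regression in [15], where the rows of $A$ are corrupted too. Our low-degree computation follows [16], [17]. What is new is the optimal way to match two moments when only $y$ may be altered, together with a decoder that works for all error patterns up to that point.

## II. Definitions And Geometry

We write $a_i^\top$ for the rows of $A$, $\|\cdot\|$ for the Euclidean or operator norm, and $\varphi$ for the density of $Z$. A property of $A$ holds *typically* if it has probability at least $1-Ce^{-cm}$ whenever $m\ge Cn$. Here $C,c>0$ depend only on the parameters fixed in the statement.

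**Good and bad components.** We take the following notion from [3].

**Definition 1.** Let $e_i\neq0$. Component $i$ is *good* if $w_i/e_i>1$ and *bad* if $w_i/e_i<1$.

The function $t\mapsto|t|+|t-w_i|$ is flat between $0$ and $w_i$. At a good component $e_i$ lies in the flat part, so that error exerts no pull on the solution of (3). To measure the pull of the others, define for $0<p\le1$
$$\Lambda(p):=e^{-z_p^2/2},\qquad\text{where }\Pr(|Z|>z_p)=p.$$
This is the share of $\mathbb E|Z|$ carried by the largest fraction $p$ of the values. In particular, $\Lambda(\eta_1)=1/2$.

**Hiding a direction.** The following picture motivates the second threshold. Let $x$ be an estimate, write $x^\star-x=\sigma v$ with $\|v\|=1$, and put $t_i=a_i^\top v$. On an intact row, the residual $r_i=y_i-a_i^\top x$ equals $\sigma t_i$. Sums of the vectors $a_i$, weighted by a function of $r_i$, reveal part of $v$ unless $t_i$ has mean zero given $r_i$. Weighted sums of the matrices $a_ia_i^\top$ do so unless $t_i^2$ has mean one given $r_i$.

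To defeat both, the adversary must pool each intact value with corrupted rows so that the corresponding points of the parabola
$$\gamma(t):=(t,\;t^2-1)$$
average to the origin. Balancing the first coordinate takes half of $\mathbb E|Z|$, which costs $\eta_1$. Balancing both costs more, because the points with large $|t|$ all lie above the horizontal axis. The cheapest set to corrupt turns out to be $\{|t|\in O\}$, where
$$O:=(t_1,t_2)\cup(\tau,\infty).$$
Its endpoints and an auxiliary number $\theta$ solve, with $b:=1/\theta-\theta$,
$$\varphi(\theta)+\varphi(1/\theta)-2\varphi(\tau)=\varphi(t_1)-\varphi(t_2), \tag{4}$$
$$\theta\varphi(\theta)-\varphi(1/\theta)/\theta=t_2\varphi(t_2)-t_1\varphi(t_1), \tag{5}$$
$$t_1+t_2=b,\qquad t_1t_2=2\tau b-1. \tag{6}$$
We define
$$\eta_2:=\Pr(|Z|\in O).$$
Numerically, $\theta\approx0.7748$, $t_1\approx0.2508$, $t_2\approx0.2649$, $\tau\approx1.0339$ and $\eta_2\approx0.3121$. We also need the functions
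$$P(t):=\max\Big\{|t|,\frac{t^2-1}{b}\Big\},\qquad Q(t):=\max\Big\{|t|,\frac{1-t^2}{b}\Big\},$$
and $\psi:=Q-(P+Q-2\tau)_+$.

**Proposition 1.** *Equations (4)–(6) have a solution with*
$$0.77<\theta<0.775,\qquad 0.24<t_1<t_2<0.28,\qquad 1.025<\tau<1.04,$$
*and $0.305<\eta_2<0.32$. Fix such a solution.*

1. *We have $\mathbb E\,\psi(Z)=2\tau\eta_2$.*
2. *There is a random variable $Y$ with a density such that $\Pr(Y\ne Z)\le\eta_2$, $\mathbb E[Z|Y]=0$ and $\mathbb E[Z^2|Y]=1$.*
3. *There is a random variable $Y$ with a density such that $\Pr(Y\ne Z)\le\eta_1$ and $\mathbb E[Z|Y]=0$.*

Part 1 drives the decoder, and parts 2 and 3 supply the hard instances. All proofs are in the Appendix.

## III. Bounds For Efficient Decoding

Our first bound is an adversarial counterpart of the $\ell_1$-$\ell_1$ bound in [3].

**Theorem 2 ($\ell_1$-$\ell_1$ decoding).** *Fix $0<h\le q<1$ with $\Lambda(h)+\Lambda(q)<1$. Typically, the following holds for all $x^\star$, $e$ and $w$. If $y=Ax^\star+e$, at most $hm$ components are bad, and $|\operatorname{supp}e\cup\operatorname{supp}w|\le qm$, then $x^\star$ is the unique solution of (3).*

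When $w=0$ every error is bad, and the condition with $h=q=\eta$ becomes $\eta<\eta_1$. Since the theorem is uniform in $w$, the side information may depend on $A$ and $y$. The next result is what lets us produce it.

**Theorem 3 (Refinement).** *Fix $\eta<\eta_2$. There is a deterministic procedure mapping $(A,y,x)$ to $x'$ for which the following typically holds. For all $x$ and all $y=Ax^\star+e+\xi$ with $\|e\|_0\le\eta m$,*
$$\|x'-x^\star\|\le\tfrac12\|x-x^\star\|+C_\eta\|\xi\|_\infty .$$
*The procedure uses $O_\eta(1)$ symmetric $n\times n$ eigendecompositions and $O_\eta(mn^2)$ further operations.*

Iterating $L$ times from $x=0$ gives error at most $2^{-L}\|x^\star\|+2C_\eta\|\xi\|_\infty$. Thus decoding under a mixture of gross and small errors, the setting of the privacy attack in [2], extends from $\eta_1$ to $\eta_2$. For exact recovery in model (1), we use the following decoder.

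1. Let $x_0$ be a solution of (2).
2. Refine $x_0$ thirteen times to get $x_1$, and put $r=y-Ax_1$.
3. Set $w_i=2r_i$ on the $\lfloor m/5\rfloor$ indices with largest $|r_i|$, and $w_i=0$ elsewhere. Output a solution of (3).

**Theorem 4 (Exact decoding).** *Fix $\eta<\eta_2$. Typically, this decoder outputs $x^\star$ for every $x^\star\in\mathbb R^n$ and every $e$ with $\|e\|_0\le\eta m$.*

The number of linear programs and eigendecompositions does not depend on the dynamic range of $e$. The first program localizes $x^\star$ at the scale of the $\lfloor m/5\rfloor$-th largest error. Refinement then turns almost all of the larger errors into good components, and few enough bad ones remain for Theorem 2.

For the converse, we draw a random unit vector $x^\star$ and pass the symbols $a_i^\top x^\star$ independently through a fixed channel. Let $\mathbb P$ be the law of $(A,y)$. Let $\mathbb Q$ be the law under which $A$ and $y$ have the same marginals but are independent. We call the two laws *indistinguishable in degree $D$* if
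$$|\mathbb E_{\mathbb P}f-\mathbb E_{\mathbb Q}f|\le o(1)\,(\mathbb E_{\mathbb Q}f^2)^{1/2},$$
uniformly over polynomials $f$ of degree at most $D$ in $A$ whose coefficients are arbitrary square-integrable functions of $y$.

**Theorem 5 (Lower bounds).** *Consider either of the following settings.*

- *(Dense) $\eta_2<\eta<1/2$ is fixed, $n\to\infty$, $m\ge2n$ and $Dm^2=o(n^3)$. The message is uniform on $\{\pm n^{-1/2}\}^n$.*
- *(Sparse) $\eta_1<\eta<1/2$ is fixed, $s\to\infty$, $s\le\sqrt n$, $m\ge2s$ and $Dm=o(s^2)$. The message is uniform among vectors with exactly $s$ nonzero entries, each equal to $\pm s^{-1/2}$.*

*In each setting there is a channel that makes at most $\eta m$ errors with probability tending to one and for which $\mathbb P$ and $\mathbb Q$ are indistinguishable in degree $D$. In contrast, any decoder that finds $x^\star$ with probability tending to one yields a test between $\mathbb P$ and $\mathbb Q$ with vanishing error.*

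At constant rate, the dense bound covers every degree $o(n)$. It still covers polynomially large degrees when $m\le n^{3/2-\varepsilon}$, so Theorems 4 and 5 meet at $\eta_2$ throughout that range. The sparse bound matches the guarantee of [4] whenever $s\log(n/s)\lesssim m\le s^{2-\varepsilon}$.

Theorem 5 is unconditional as a statement about polynomials. Reading it as hardness for all efficient algorithms relies on the low-degree heuristic [16], which is unproved.

## IV. Conclusions

Gaussian codes of constant rate can be decoded exactly, in polynomial time, from any fraction of adversarial errors below $\eta_2\approx0.3121$, and this constant is optimal in the low-degree model. The linear programming threshold $0.239$ is the price of hiding one conditional moment, and $\eta_2$ is the price of hiding two. Between the two, the received word contains enough side information for $\ell_1$-$\ell_1$ minimization to succeed. Our constants grow quickly as $\eta\to\eta_2$, and we have not determined the best rate for a given $\eta$.

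## Appendix: Proofs

### A. Proof of Proposition 1

*Existence.* Let $\theta\in[0.77,0.775]$, so that $0.515<b<0.529$. Each term below is monotone in $\theta$, and the endpoint values give
$$0.0044<\theta\varphi(\theta)-\varphi(1/\theta)/\theta<0.0061,\qquad 0.4671<\varphi(\theta)+\varphi(1/\theta)<0.4702. \tag{7}$$
On $[0.24,0.28]$ we have $(t\varphi)'=(1-t^2)\varphi\in(0.35,0.37)$. Hence (5) determines $t_{1,2}=b/2\mp d$, with $d\in(0.005,0.009)$ continuous in $\theta$. The right side of (4) then lies in $(0,0.002)$, so (4) determines a continuous $\tau\in(1.025,1.04)$.

The remaining equation is $\tau=(1+t_1t_2)/(2b)$. At the endpoints we have:

| $\theta$ | $\varphi(\theta)$ | $\varphi(1/\theta)$ | $d$ | $\tau$ | $(1+t_1t_2)/(2b)$ |
|---|---|---|---|---|---|
| 0.770 | 0.296595 | 0.171658 | 0.00760 | 1.0356 | 1.0117 |
| 0.775 | 0.295451 | 0.173530 | 0.00703 | 1.0338 | 1.0346 |

The intermediate value theorem gives a solution. The ranges of $d$ and $\tau$ give $0.305<\eta_2<0.32$.

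*Part 1.* For $0\le t\le\theta$ we have $P+Q=t+(1-t^2)/b$, which by (6) exceeds $2\tau$ exactly on $(t_1,t_2)$. On $[\theta,1/\theta]$ we have $P+Q=2t$, and beyond that $P+Q\ge2t>2\tau$. So $P+Q>2\tau$ exactly when $|t|\in O$.

Put $K=[0,\infty)\setminus O$. Equations (4) and (5) say, respectively,
$$\int_\theta^\tau t\varphi=\int_{t_1}^{t_2}t\varphi+\int_\tau^{1/\theta}t\varphi,\qquad \int_{K\cap[0,\theta]}(1-t^2)\varphi=\int_{1/\theta}^\infty(t^2-1)\varphi. \tag{8}$$
Adding the first identity to $1/b$ times the second gives $\int_KQ\varphi=\int_OP\varphi$. Therefore
$$\mathbb E\psi(Z)=2\int_KQ\varphi-2\int_OP\varphi+2\tau\eta_2=2\tau\eta_2 .$$

*Part 2.* We construct finite nonnegative measures $\nu_u$, for $u\in K$, with two properties:

- $\int\gamma\,d\nu_u=(u,1-u^2)=-\gamma(-u)$.
- The image of $\int_K\nu_u\,\varphi(u)\,du$ under $t\mapsto|t|$ has density $\varphi\mathbf 1_O$.

Given these, let the law of $(Z,Y)$ be the sum of
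$$\int_K(\delta_{-u}+\nu_u)\otimes\delta_{-u}\;\varphi(u)\,du$$
and its reflection through the origin. The second property makes $Z$ standard Gaussian, and the first gives $\mathbb E[\gamma(Z)|Y]=0$. Also $Y$ has a density, and $\Pr(Y=Z)\ge2\int_K\varphi=1-\eta_2$. We define $\nu_u$ on three ranges.

(a) For $2/5\le u\le1/\tau$, put $\nu_u=u^2\delta_{1/u}$. These measures use up the density $t^{-4}\varphi(1/t)$ on $[\tau,5/2]$. That density is less than $\varphi(t)$: the inequality is equivalent to $\sinh\lambda<2\lambda$ for $\lambda=2\log t$, which holds at $t=5/2$ and hence on $(1,5/2]$ by convexity.

Let $L_1,L_2,L_3$ be the unused parts of the measure $\varphi(t)\,dt$ on $(t_1,t_2)$, $(\tau,1/\theta)$ and $(1/\theta,\infty)$. Put $\ell_j=\int\gamma\,dL_j$.

(b) Let $1/\tau<u\le\tau$. The vector $(u,1-u^2)$ has slope at most $\tau-1/\tau$ in absolute value. Since $\gamma(t)$ has slope $t-1/t$, the slope of $\ell_1$ is below $-3$ and that of $\ell_2$ is above $\tau-1/\tau$. So
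$$(u,1-u^2)=\lambda_1(u)\ell_1+\lambda_2(u)\ell_2\qquad\text{with }\lambda_1,\lambda_2\ge0 .$$
Put $\nu_u=\lambda_1L_1+\lambda_2L_2$. Equations (4) and (5) are the two coordinates of
$$\int_\theta^\tau(u,1-u^2)\varphi=\int_{t_1}^{t_2}\gamma\varphi+\int_\tau^{1/\theta}\gamma\varphi .$$
Subtracting the contribution of $u\in[\theta,1/\tau]$, already matched in (a), gives $\int_{1/\tau}^\tau(u,1-u^2)\varphi=\ell_1+\ell_2$. By linear independence, $\int\lambda_1\varphi=\int\lambda_2\varphi=1$. Thus $L_1$ and $L_2$ are used up exactly.

(c) Let $u\in K\cap[0,2/5)$, and write $\ell_3=(H,V)$. By (7) and (8),
$$H=\varphi(1/\theta)+\varphi(\theta)-\varphi(2/5)>0.09,\qquad V=\int_{K\cap[0,2/5)}(1-u^2)\varphi<0.15 .$$
Hence $u/(1-u^2)<1/2<H/V$, and
$$(u,1-u^2)=\lambda_+(H,V)+\lambda_-(-H,V)\qquad\text{with }\lambda_\pm\ge0 .$$
Let $\nu_u$ be $\lambda_+L_3$ plus $\lambda_-$ times the reflection of $L_3$. The sum $\lambda_++\lambda_-=(1-u^2)/V$ integrates to one against $\varphi$ over this range, so $L_3$ is used up exactly.

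*Part 3.* Let $z=\sqrt{2\log2}$. If $|Z|\le z$, put $Y=Z$. Otherwise put $Y=-\operatorname{sign}(Z)U$, where $U$ is independent with density proportional to $u\varphi(u)$ on $[0,z]$. Since $\int_0^zt\varphi=\int_z^\infty t\varphi$, the two contributions to $\mathbb E[Z|Y]$ cancel. ∎

### B. A uniform law of large numbers

**Lemma 6.** *Fix $k\ge1$, $\delta>0$ and a function $F:\mathbb R^k\to\mathbb R$ that is a Lipschitz function plus a multiple of $\|\cdot\|^2$. Let $G\sim N(0,I_k)$. Typically, $\|A\|\le2\sqrt m$ and*
$$\Big|\frac1m\sum_iF(U^\top a_i)-\mathbb EF(G)\Big|\le\delta$$
*for all $U\in\mathbb R^{n\times k}$ with orthonormal columns.*

*Proof.* With probability at least $1-2e^{-t^2/2}$, all singular values of $A$ lie within $\sqrt n+t$ of $\sqrt m$ [18, Cor. 5.35]. This handles the norm bound and the quadratic part.

Now let $F$ be $L$-Lipschitz. For fixed $U$, the average is an $L/\sqrt m$-Lipschitz function of $A$. By Gaussian concentration, it deviates by $\delta/2$ with probability at most $2e^{-m\delta^2/(8L^2)}$. When $\|A\|\le2\sqrt m$, the average is also $2L$-Lipschitz in $U$ for the Frobenius norm. A union bound over a $\delta/(4L)$-net, of size at most $(1+8L\sqrt k/\delta)^{nk}$, completes the proof. ∎

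Apply the lemma to $|t|$ and $(|t|-z_p)_+$. Since $pz_p+\mathbb E(|Z|-z_p)_+=\sqrt{2/\pi}\,\Lambda(p)$, for fixed $p$ and $\delta$ we typically have
$$\|Av\|_1\ge m\big(\sqrt{2/\pi}-\delta\big),\qquad \|(Av)_I\|_1\le m\big(\sqrt{2/\pi}\,\Lambda(p)+\delta\big) \tag{9}$$
for all unit vectors $v$ and all sets $I$ with $|I|\le pm$.

### C. Proof of Theorem 2

Let $f(u)=\|u\|_1+\|u-w\|_1$. Let $B$ be the set of bad components and $J=\operatorname{supp}e\cup\operatorname{supp}w$. The $i$-th summand of $f$ is $2$-Lipschitz. It is minimized at $e_i$ if $i\notin B$, and it equals $2|u_i|$ if $i\notin J$. Hence
$$f(e+u)-f(e)\ge2\big(\|u\|_1-\|u_J\|_1-\|u_B\|_1\big).$$
For $u=Az$, (9) bounds the right side below by
$$2m\|z\|\Big(\sqrt{2/\pi}\,\big(1-\Lambda(q)-\Lambda(h)\big)-3\delta\Big).$$
This is positive for small $\delta$ and $z\ne0$. In other words, the range of $A$ meets the tangent cone of $f$ at $e$ only at the origin. Since $y-Ax=e+A(x^\star-x)$, the theorem follows. ∎

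### D. Proof of Theorem 3

Put
$$\kappa=\eta_2-\eta,\qquad\delta=\frac{\kappa}{12},\qquad k=\Big\lceil\frac{16}{\kappa^2}\Big\rceil,\qquad\rho=\frac{\kappa}{8\sqrt{k+1}},\qquad\alpha=\|\xi\|_\infty .$$
We invoke Lemma 6 for finitely many functions that depend only on $\eta$. The rest of the argument is deterministic. For an estimate $x$, write $x^\star-x=\sigma v$ with $\sigma\ge0$ and $\|v\|=1$. Put $t_i=a_i^\top v$, $r=y-Ax$ and $S=\operatorname{supp}e$.

*Step 1: the scale.* Let $R(x)$ be the $\lceil m/2\rceil$-th smallest $|r_i|$. Lemma 6, applied to $\min\{1,(2-10|t|)_+\}$ and to $t^2$, shows that at most $0.13m$ indices have $|t_i|<1/10$ and at most $0.13m$ have $|t_i|>3$. Since $|S|<0.32m$,
$$\sigma/10-\alpha\le R(x)\le3\sigma+\alpha. \tag{10}$$
In Steps 2–4 we assume $\sigma>\alpha/\delta$. Then $R/4\le\sigma\le14R$. So one of the $O_\eta(1)$ numbers $\hat\sigma=(1+\delta)^jR/4$, with $1\le(1+\delta)^j\le64$, satisfies $|\hat\sigma/\sigma-1|\le\delta$. We analyze this value.

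*Step 2: a quadratic function that is large at $v$.* Let $I=\{i:|r_i|\le\theta\hat\sigma\}$, and compute
$$g=\frac1m\sum_{i\notin I}\operatorname{sign}(r_i)\,a_i,\qquad M=\frac1{bm}\sum_{i\in I}\big(I_n-a_ia_i^\top\big).$$
Then $g^\top v+v^\top Mv$ is the average of the scores $\operatorname{sign}(r_i)t_i$ for $i\notin I$ and $(1-t_i^2)/b$ for $i\in I$. Every score is at least $-P(t_i)$.

If $i\notin S$, then $|r_i/\sigma-t_i|\le\delta$, so the score is either $|t_i|$ or $(1-t_i^2)/b$. It is the larger of the two unless $\big||t_i|-\theta\big|\le2\delta$. In that case the two differ by at most $10\delta$, because their difference vanishes at $\theta$ and is $5$-Lipschitz on $[0,1]$. So the score is at least $Q(t_i)-10\delta$.

Using $P+Q\le2\tau+(P+Q-2\tau)_+$, we obtain
$$\begin{aligned}g^\top v+v^\top Mv&\ge\frac1m\sum_iQ(t_i)-\frac1m\sum_{i\in S}(P+Q)(t_i)-10\delta\\&\ge\frac1m\sum_i\psi(t_i)-2\tau\eta-10\delta .\end{aligned}$$
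The function $\psi(t)+t^2/b$ is Lipschitz. Lemma 6 and part 1 of Proposition 1 therefore give
$$g^\top v+v^\top Mv\ge2\tau\kappa-11\delta\ge\kappa. \tag{11}$$

*Step 3: few directions are large.* Let $W$ be the span of $g$ and the eigenvectors of the $k$ largest eigenvalues of $M$. If $n\le k$, take $W=\mathbb R^n$. Let $\Pi$ be the orthogonal projection onto $W$. We claim that $\|\Pi v\|\ge\kappa/8$.

We may assume $n>k$. We have $\mathbb E(k-\|G\|^2)_+\le\sqrt{k/2}$ and $b>1/2$. So for every $U$ with $k$ orthonormal columns, Lemma 6 gives
$$\operatorname{tr}(U^\top MU)\le\frac1{bm}\sum_{i=1}^m\big(k-\|U^\top a_i\|^2\big)_+\le2\sqrt k .$$
This holds however the adversary influences $I$. Hence the $k$-th largest eigenvalue of $M$ is at most $2/\sqrt k\le\kappa/2$. Also $M\preceq2I_n$ and $\|g\|\le2$. By (11),
$$\kappa\le2\|\Pi v\|+2\|\Pi v\|^2+\kappa/2\le4\|\Pi v\|+\kappa/2,$$
which proves the claim.

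*Step 4: a short list.* Since $\dim W\le k+1$, any orthonormal basis of $W$ contains, up to sign, a vector $u$ with $u^\top v\ge\rho$. With $\lambda=\hat\sigma/\sigma$,
$$\|x+\rho\hat\sigma u-x^\star\|^2\le\sigma^2\big(1-\rho^2(2\lambda-\lambda^2)\big)\le\sigma^2(1-\rho^2/2).$$
Define the *children* of $x$ to be $x$ itself and the points $x\pm\rho\hat\sigma u$, over all grid values $\hat\sigma$ and all basis vectors $u$ of the corresponding $W$. There are $O_\eta(1)$ children, and they are computable from $(A,y,x)$.

*Step 5: selection.* Generate all descendants to a depth $L$ with $(1-\rho^2/2)^{L/2}\le1/60$. One of them has error at most $\max\{\sigma/60,\alpha/\delta\}$. Let $x'$ be a descendant with least $R$. Applying (10) twice,
$$\|x'-x^\star\|\le30\max\{\sigma/60,\alpha/\delta\}+20\alpha\le\sigma/2+(30/\delta+20)\alpha .\qquad∎$$

### E. Proof of Theorem 4

Let $p=\lfloor m/5\rfloor$. Let $I$ index the $p$ largest $|e_i|$, and put $\Delta=\min_{i\in I}|e_i|$. For $u=A(x^\star-x_0)$, optimality gives $\|e+u\|_1\le\|e\|_1$. Hence
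$$\|u\|_1-2\|u_I\|_1\le2\|e_{I^c}\|_1\le2m\Delta .$$
Since $\Lambda(1/5)<0.44$, (9) with $\delta=0.005$ bounds the left side below by $0.08\,m\|x_0-x^\star\|$. Thus $\|x_0-x^\star\|\le25\Delta$, and Theorem 3 gives $\|x_1-x^\star\|\le\Delta/200$.

If $\Delta=0$, then $r=e$ and $w=2e$, so no component is bad and $w$ has the same support as $e$.

Suppose $\Delta>0$, and let $N=\{i:|r_i-e_i|>\Delta/5\}$. Since $\|r-e\|\le2\sqrt m\,\Delta/200$, we have $|N|\le m/400$. Every index in $I\setminus N$ has $|r_i|\ge4\Delta/5$. Therefore at least $p-|N|$ of the $p$ selected indices have $|r_i|\ge4\Delta/5$, and at least $p-2|N|$ of these lie outside $N$. For each such index, $e_i$ lies strictly between $0$ and $w_i=2r_i$, so the component is good.

In both cases, for $m\ge200$, the number of bad components is at most $0.32m-p+m/200\le0.13m$, and
$$|\operatorname{supp}e\cup\operatorname{supp}w|\le0.32m+m/200<m/3 .$$
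Finally, $\Lambda(0.13)+\Lambda(1/3)<0.32+0.63<1$, so Theorem 2 applies. ∎

### F. Proof of Theorem 5

*The channel.* Start from the conditional law of $Y$ given $Z$ in Proposition 1, using part 2 in the dense case and part 3 in the sparse case. With a small fixed probability, replace the output by an independent copy of $Y$. This preserves the law of $Y$ and the moment conditions, and it keeps the error probability below $\eta$. The law of large numbers gives the bound on the number of errors. (The replacement is not needed in the proof. It removes the exact two-valued structure that lattice methods exploit [19].)

*Decoding gives a test.* Under $\mathbb Q$, the vector $y$ has a density and is independent of $A$. Almost surely, no $x$ satisfies more than $n$ of the equations $a_i^\top x=y_i$, and no $s$-sparse $x$ satisfies more than $s$. So it suffices to check whether the decoded message satisfies at least $(1-\eta)m$ equations and, in the sparse case, is $s$-sparse.

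*Low-degree bound.* Let $h_j$ be the orthonormal Hermite polynomials, and put $\zeta_j(Y)=\mathbb E[h_j(Z)|Y]$. Then $\mathbb E\zeta_j^2\le1$. Moreover $\zeta_j=0$ for $1\le j<p$, where now $p=3$ in the dense case and $p=2$ in the sparse case.

For a multi-index $\beta\in\mathbb N^n$ and a unit vector $x$, the multivariate orthonormal Hermite polynomials satisfy
$$\mathbb E[H_\beta(a)\mid a^\top x]=\sqrt{|\beta|!/\beta!}\;x^\beta\,h_{|\beta|}(a^\top x).$$
Under $\mathbb P$, the vector $y$ is independent of $x^\star$. Therefore
$$\mathbb E_{\mathbb P}\Big[\prod_iH_{\beta_i}(a_i)\,\Big|\,y\Big]=\prod_i\zeta_{|\beta_i|}(y_i)\cdot\mathbb E\prod_i\sqrt{|\beta_i|!/\beta_i!}\;(x^\star)^{\beta_i}.$$
Expand $f$ in the products $\prod_iH_{\beta_i}(a_i)$, and apply Cauchy–Schwarz and the multinomial theorem. With $x'$ an independent copy of $x^\star$, this gives
$$\frac{|\mathbb E_{\mathbb P}f-\mathbb E_{\mathbb Q}f|^2}{\mathbb E_{\mathbb Q}f^2}\le\sum_{\ell=1}^D\mathbb E\langle x^\star,x'\rangle^\ell\sum_{j_1+\dots+j_m=\ell}\ \prod_i\mathbb E\zeta_{j_i}^2. \tag{12}$$

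A nonzero term of the inner sum has at most $\ell/p$ positive indices $j_i$. In both settings $D\le m$ eventually, so the inner sum is at most
$$2^\ell\sum_{i\le\ell/p}\binom mi\le2^\ell\Big(\frac{3pm}{\ell}\Big)^{\ell/p}.$$

In the dense case, $\mathbb E\langle x^\star,x'\rangle^\ell\le(\ell/n)^{\ell/2}$. Hence (12) is at most $\sum_{\ell\ge1}(CDm^2/n^3)^{\ell/6}=o(1)$.

In the sparse case, $|\langle x^\star,x'\rangle|\le J/s$, where $J$ is the size of the intersection of the two supports. The $i$-th factorial moment of $J$ is at most $(s^2/n)^i\le1$. So $\mathbb EJ^\ell$ is at most the $\ell$-th Bell number, which is at most $\ell^\ell$. Hence (12) is at most $\sum_{\ell\ge1}(CDm/s^2)^{\ell/2}=o(1)$. ∎
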